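# Weyl's law on Sierpinski carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every generalized Sierpinski carpet the Dirichlet and Neumann eigenvalue counting functions equal $\lambda^{d_s/2}G(\lambda)+O(\lambda^\theta)$, where $G$ is multiplicatively periodic and $\theta<d_s/2$. Periodic asymptotics were previously known for the heat trace and the integrated counting function. On planar carpets we prove that no eigenfunction vanishes on an open set, and deduce that $G$ is continuous. For planar carpets and the Menger sponge we obtain a two-term law at almost every energy. We also construct carpets on which $G$ is nonconstant and the Weyl formula has no remainder on long intervals.

## 1. Introduction

Fix integers $d\ge2$, $l\ge3$ and a set $S\subsetneq\{0,\dots,l-1\}^d$. Put $m=\#S$ and $F_i(x)=(x+i)/l$. Let $K$ be the nonempty compact set with $K=\bigcup_{i\in S}F_i(K)$. It is a *generalized Sierpinski carpet*, or *carpet* for short, if $Q_1=\bigcup_{i\in S}F_i([0,1]^d)$ satisfies the conditions of [BBKT]:

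- $Q_1$ is invariant under the isometries of the cube.
- $Q_1$ is connected.
- $Q_1$ contains the one-dimensional edges of the cube.
- (Non-diagonality.) The intersection of $Q_1$ with any box of the grid $l^{-1}\mathbb Z^d$ whose sides have length $1/l$ or $2/l$ has empty or connected interior.

The standard carpet ($d=2$, $l=3$, $m=8$) and the Menger sponge ($d=3$, $l=3$, $m=20$) are examples.

Each carpet has a canonical Laplacian [BB, KZ, BBKT]. Let $d_w$ be its walk dimension, and put
$$\tau=l^{d_w},\qquad \alpha=\frac{\log m}{\log\tau}=\frac{d_s}{2}.$$
Let $N_{\rm N}(\lambda)$ and $N_{\rm D}(\lambda)$ count the eigenvalues $\le\lambda$ with Neumann and Dirichlet conditions on $\partial K=K\setminus(0,1)^d$.

### Previous results

For post-critically finite fractals in the lattice case, Kigami and Lapidus [KL] proved Weyl's law with a periodic coefficient, and Kigami [Ki] estimated the remainder. Strichartz [S] found an exact formula on the Sierpinski gasket, valid at almost every energy. Gu and Qiu [GQ] obtained second terms for domains in such fractals. These results rely on cells meeting in finite sets, which makes $N_{\rm N}-N_{\rm D}$ bounded.

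On a carpet, changing the boundary condition is a perturbation of infinite rank. Heat kernel bounds give $N(\lambda)\asymp\lambda^\alpha$. Hambly [H] proved periodic asymptotics for the heat trace and the integrated counting function. Kajino [Ka1, Ka2] proved a sharp remainder and then a full expansion for the heat trace. It follows that $m^{-n}N(\tau^nt)$ converges at the continuity points of a limit function. This does not give the Weyl law
$$N(\lambda)=\lambda^\alpha\bigl(G(\lambda)+o(1)\bigr),\qquad G(\tau\lambda)=G(\lambda).\tag{1}$$
The obstacle is discussed in [H, §4.2], [Ka1, §9] and [Ch, §2.3]. The law (1) is conjectured, with numerical support, in [BKS, §4]. To my knowledge it had not been proved for any carpet, and neither had continuity or nonconstancy of $G$.

### New results

An eigenfunction is *localized* if it is both a Dirichlet and a Neumann eigenfunction. Let $\operatorname{loc}(\lambda)$ be the dimension of the space of these with eigenvalue $\lambda$.

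**Theorem 1 (Weyl's law).** *For every carpet there is a right-continuous function $G$, bounded above and away from zero, with $G(\tau\lambda)=G(\lambda)$, such that $\mathcal N(\lambda):=\lambda^\alpha G(\lambda)$ satisfies*
$$N_{\rm D}(\lambda)\le\mathcal N(\lambda)\le N_{\rm N}(\lambda)\quad(\lambda>0),$$
$$N_{\rm N}(\lambda)-N_{\rm D}(\lambda)\le C\lambda^\theta\quad(\lambda\ge1),\qquad \theta=\frac{\log(m^d-1)}{d\log\tau}<\alpha .$$
*Thus (1) holds for both boundary conditions, with remainder $O(\lambda^\theta)$. For the standard carpet one may take $\theta=\log56/(2\log\tau)$. Moreover*
$$\mathcal N(\lambda)-\mathcal N(\lambda-)=\sup_{n\ge0}m^{-n}\operatorname{loc}(\tau^n\lambda).\tag{2}$$

**Theorem 2 (unique continuation).** *If $d=2$, no Dirichlet or Neumann eigenfunction vanishes on a nonempty open subset of $K$. There are no localized eigenfunctions, $G$ is continuous, and eigenvalue multiplicities are $O(\lambda^\theta)$.*

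On the gasket, in contrast, localized eigenfunctions exist and $G$ is discontinuous.

For the second term, put
$$m_1=\#\{i\in S:i_1=0\},\quad m_2=\#\{i\in S:i_1=i_2=0\},\quad \kappa=\min_{0\le j<l}\#\{i\in S:i_1=j\}.$$
By symmetry, $m_2<m_1<m$. Let $e$ be the number of unordered pairs of cubes of $Q_1$ that share a $(d-1)$-dimensional face, and put $\eta=e/(2d(m-m_1))$.

**Theorem 3 (two-term law).** *Suppose $\kappa<m_1$, as holds for all planar carpets and for the Menger sponge. There is a locally integrable function $\mathcal B\ge0$ on $(0,\infty)$, not almost everywhere zero, with $\mathcal B(\tau t)=m_1\mathcal B(t)$, such that for every $\rho>\max(\kappa,m_2)$,*
$$\begin{aligned}N_{\rm N}(\tau^nt)&=m^n\mathcal N(t)+\eta\, m_1^n\mathcal B(t)+O(\rho^n),\\ N_{\rm D}(\tau^nt)&=m^n\mathcal N(t)-(1-\eta)\,m_1^n\mathcal B(t)+O(\rho^n).\end{aligned}$$
*These hold as $n\to\infty$, both in $L^1[1,\tau]$ and for almost every $t>0$.*

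For the standard carpet the three terms have sizes $8^n$, $3^n$ and $(2+\varepsilon)^n$, and $\eta=2/5$. For the Menger sponge they have sizes $20^n$, $8^n$ and $(4+\varepsilon)^n$, and $\eta=1/3$.

**Theorem 4 (oscillation and exact asymptotics).** *For every $\Lambda>1$ there are a planar carpet and $t_0>0$ such that*
$$N_{\rm D}(\tau^nt)=N_{\rm N}(\tau^nt)=4m^n\qquad\text{for all }n\ge0,\ t\in[t_0,\Lambda t_0].$$
*For this carpet $G$ is nonconstant, so $N(\lambda)/\lambda^{\alpha}$ has no limit.*

The idea behind Theorem 1 is a cancellation. Reflections split a block of $2^d$ cells into $2^d$ mixed boundary problems on one cell. One summand of the block's Neumann problem is congruent to one summand of its Dirichlet problem. Hence $N_{\rm N}-N_{\rm D}$ grows strictly more slowly than the number of cells.

Several ingredients have precedents. The self-similar bracketing is that of [KL], and even and odd splitting is used in [S]. Friedlander's use of reflection symmetry for periodic operators [Fr] suggested looking for a cancellation. The link between jumps and localized eigenfunctions is known in the finitely ramified case [BK, Ki]. Combining nodal counts with planarity goes back to Cheng [Cg].

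I do not determine the optimal pointwise remainder, whether $G$ is continuous for $d\ge3$, or whether $G$ is nonconstant for the standard carpet.

## 2. Preliminaries

All functions are real. For $w\in S^n$ put $F_w=F_{w_1}\circ\dots\circ F_{w_n}$, and call $K_w=F_w(K)$ an *$n$-cell*. Let $\mu$ be the uniform self-similar probability measure. Each $n$-cell has measure $m^{-n}$, and distinct $n$-cells meet in null sets. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mu)$. The space $K$ is path connected and locally path connected.

Let $(\mathcal E,\mathcal F)$ be the canonical regular Dirichlet form, and write $\mathcal E(u)=\mathcal E(u,u)$. Put $\mathcal C=\mathcal F\cap C(K)$ and $r=m/\tau$. We use four known facts.

**(F1)** ([BBKT]; stated in this form in [Ka3, §§2–3].) Constants have zero energy. The space $\mathcal C$ and the energy are invariant under the isometries of the cube. A function $u\in C(K)$ lies in $\mathcal C$ if and only if every $u\circ F_i$ does. For $u\in\mathcal F$ we have $u\circ F_i\in\mathcal F$ and
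$$\mathcal E(u)=r^{-1}\sum_{i\in S}\mathcal E(u\circ F_i).$$

**(F2)** ([BB, BBKT].) For $0<s\le1$, the heat kernel and the associated diffusion satisfy
$$p_s(x,y)\le Cs^{-\alpha},\qquad \mathbb P_x\Bigl(\sup_{s'\le s}|X_{s'}-x|\ge\delta\Bigr)\le C\exp\bigl(-c(\delta^{d_w}/s)^{1/(d_w-1)}\bigr).$$
In particular the spectrum is discrete.

**(F3)** If $d=2$, then $\mathcal F=\mathcal C$ and
$$|u(x)-u(y)|^2\le C|x-y|^\gamma\mathcal E(u),\qquad \gamma=d_w-\log_lm>0.$$
This is the Hölder embedding that follows from the two-sided heat kernel bounds of [BB, BBKT]; see [GHL].

**(F4)** ([Ka2].) The Neumann heat trace exceeds the Dirichlet heat trace by at least $c\,s^{-\log m_1/\log\tau}$ for small times $s$.

Theorem 1 uses only (F1) and discreteness of the spectrum. Fact (F4) is used only to show that $\mathcal B$ is not zero.

For a space $\mathcal D$ of functions with an energy and an $L^2$ norm, let $N(\mathcal D;\lambda)$ be the number of its min–max values that are $\le\lambda$. For the spaces below, these values are the eigenvalues of the closed form. The count increases with $\mathcal D$. It is additive over direct sums that are orthogonal for both the energy and the norm.

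For open $U\subset K$ put
$$\mathcal C(U)=\{u\in\mathcal C:u=0\text{ on }K\setminus U\},\qquad N(U;\lambda)=N(\mathcal C(U);\lambda).$$
For $u\in\mathcal C(U)$, the truncations $u_\varepsilon=u-\max(-\varepsilon,\min(u,\varepsilon))$ have compact support in $U$ and converge to $u$ in $\mathcal F$ [FOT, Theorem 1.4.2]. So $N(U;\cdot)$ counts the eigenvalues of the diffusion killed on leaving $U$. In particular $N_{\rm N}=N(K;\cdot)$ and $N_{\rm D}=N(K\setminus\partial K;\cdot)$. Let $\mathcal F_0$ be the closure of $\mathcal C(K\setminus\partial K)$, and put
$$\xi=N_{\rm N}-N_{\rm D}\ge0.$$

**Lemma 5.** *If $U$ and $V$ are disjoint open sets, then $\mathcal C(U\cup V)=\mathcal C(U)\oplus\mathcal C(V)$, orthogonally for the energy and the norm.*

*Proof.* Suppose first that $u\in\mathcal C$ has compact support in $U\cup V$. For large $n$, no $n$-cell meets the supports of both $u1_U$ and $u1_V$. By (F1), both functions lie in $\mathcal C$ and are orthogonal. For general $u\in\mathcal C(U\cup V)$, apply this to $u_\varepsilon$. By orthogonality, $u_\varepsilon1_U$ and $u_\varepsilon1_V$ are Cauchy in $\mathcal F$ as $\varepsilon\to0$, and they converge uniformly to $u1_U$ and $u1_V$. ∎

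## 3. Proof of Theorem 1

A *block* is a set of $2^d$ cells of the same level $n$ whose cubes fill a cube of side $2l^{-n}$.

Let $W$ be a block or a single $n$-cell. Let $\mathcal C_W$ be the space of continuous functions $u$ on the union of its cells such that $u\circ F_w\in\mathcal C$ for each $w\in W$. Give it the energy $r^{-n}\sum_{w\in W}\mathcal E(u\circ F_w)$ and the squared norm $m^{-n}\sum_{w\in W}\|u\circ F_w\|^2$. Let $\mathcal C_W^0$ be the subspace of functions vanishing on the boundary of the cube of $W$. For a single cell,
$$N(\mathcal C_W;\tau^n\lambda)=N_{\rm N}(\lambda),\qquad N(\mathcal C_W^0;\tau^n\lambda)=N_{\rm D}(\lambda).$$

Partition the $n$-cells into blocks and single cells. By (F1), extension by zero and restriction give inclusions that preserve energy and norm:
$$\bigoplus_W\mathcal C_W^0\ \subset\ \mathcal C(K\setminus\partial K)\ \subset\ \mathcal C\ \subset\ \bigoplus_W\mathcal C_W.\tag{3}$$
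Taking $n=1$ and no blocks gives the usual bracketing:
$$mN_{\rm D}(\lambda)\le N_{\rm D}(\tau\lambda)\le N_{\rm N}(\tau\lambda)\le mN_{\rm N}(\lambda).\tag{4}$$

**Lemma 6.** *For a block $W$ of level $n$ and every $\lambda$,*
$$N(\mathcal C_W;\tau^n\lambda)-N(\mathcal C_W^0;\tau^n\lambda)\le(2^d-1)\,\xi(\lambda).$$

*Proof.* Rescale the cube of $W$ to $[-1,1]^d$. By the symmetry of $K$, the cells become the images of $K$ under the sign changes of the coordinates. These sign changes preserve $\mathcal C_W$, $\mathcal C^0_W$, the energy and the norm. So both spaces split orthogonally into sectors indexed by $J\subset\{1,\dots,d\}$. Sector $J$ consists of the functions that are odd in $x_j$ for $j\in J$ and even in the other coordinates.

Put $A_J=\bigcup_{j\in J}\{x_j=0\}$ and $A^+=\bigcup_{j=1}^d\{x_j=1\}$. Restriction to $K$ maps sector $J$ of $\mathcal C_W$ bijectively onto $\mathcal C(K\setminus A_J)$. Its inverse sends $v$ to the continuous function
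$$v(|x_1|,\dots,|x_d|)\prod_{j\in J}\operatorname{sgn}x_j .$$
Restriction divides Rayleigh quotients by $\tau^n$, and it maps sector $J$ of $\mathcal C^0_W$ onto $\mathcal C(K\setminus(A_J\cup A^+))$. Therefore
$$N(\mathcal C_W;\tau^n\lambda)=\sum_JN(K\setminus A_J;\lambda),\qquad N(\mathcal C^0_W;\tau^n\lambda)=\sum_JN(K\setminus(A_J\cup A^+);\lambda).$$

The symmetry $x\mapsto(1,\dots,1)-x$ carries $A_{\{1,\dots,d\}}$ to $A^+$. So the term $J=\{1,\dots,d\}$ of the first sum equals the term $J=\emptyset$ of the second. Each sum has $2^d-1$ other terms, and all of them lie between $N_{\rm D}(\lambda)$ and $N_{\rm N}(\lambda)$. ∎

**Lemma 7.** *Every carpet has a block of level $d$.*

*Proof.* Consider the $2^d$ grid cubes of side $l^{-d}$ with common vertex $(l^{-1},l^{-2},\dots,l^{-d})$. The $j$th coordinate of the lowest corner of such a cube is $l^{-j}$ or $l^{-j}-l^{-d}$. Its $d$ digits in base $l$ are therefore
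$$(0,\dots,0,\mathbf 1,0,\dots,0)\quad\text{or}\quad(0,\dots,0,\mathbf 0,l-1,\dots,l-1),$$
with the bold digit in position $j$.

For each $k$, the vector formed by the $k$th digits of the $d$ coordinates thus has all entries in $\{0,l-1\}$, except possibly the $k$th. This vector belongs to $S$, because $Q_1$ contains the edges of the cube. Hence all $2^d$ cubes are cubes of $d$-cells. ∎

Apply (3) with $n=d$, using this block and $m^d-2^d$ single cells. Lemma 6 gives
$$\xi(\tau^d\lambda)\le(m^d-1)\,\xi(\lambda).\tag{5}$$
Since $\xi$ is bounded on $[1,\tau^d]$, iteration gives $\xi(\lambda)\le C\lambda^\theta$ for $\lambda\ge1$.

In the standard carpet the block has cube $[2/9,4/9]\times[0,2/9]$. Its eight images under the symmetries of the square have disjoint interiors. Using all eight replaces $63$ by $56$ in (5).

By (4), $m^{-n}N_{\rm D}(\tau^n\lambda)$ is nondecreasing in $n$ and $m^{-n}N_{\rm N}(\tau^n\lambda)$ is nonincreasing. Since $\tau^\theta<m$, their difference tends to zero locally uniformly on $(0,\infty)$. Let $\mathcal N$ be their common limit. It is nondecreasing and right-continuous, lies between $N_{\rm D}$ and $N_{\rm N}$, and satisfies $\mathcal N(\tau\lambda)=m\mathcal N(\lambda)$. It is positive because $N_{\rm D}$ is eventually positive. So $G(\lambda)=\lambda^{-\alpha}\mathcal N(\lambda)$ has the stated properties.

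It remains to prove (2). Let $\operatorname{mult}(\lambda)$ be the Neumann multiplicity of $\lambda$. We claim that
$$\operatorname{mult}(\lambda)-\xi(\lambda)\le\operatorname{loc}(\lambda)\le\operatorname{mult}(\lambda).\tag{6}$$
The upper bound is clear. For the lower bound, take the span of the Dirichlet eigenfunctions with eigenvalue $\le\lambda$. Within it, take the subspace orthogonal to all Neumann eigenfunctions with eigenvalue $<\lambda$. This subspace has dimension at least
$$N_{\rm D}(\lambda)-N_{\rm N}(\lambda-)=\operatorname{mult}(\lambda)-\xi(\lambda).$$
Each $u$ in it satisfies $\mathcal E(u)\le\lambda\|u\|^2$, while its Neumann expansion involves only eigenvalues $\ge\lambda$. So $u$ lies in the Neumann eigenspace of $\lambda$. Since $u\in\mathcal F_0$, it also lies in the Dirichlet eigenspace. This proves (6).

By local uniform convergence and (6),
$$\mathcal N(\lambda)-\mathcal N(\lambda-)=\lim_n m^{-n}\operatorname{mult}(\tau^n\lambda)=\lim_n m^{-n}\operatorname{loc}(\tau^n\lambda).$$
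Finally, let $u$ be localized with eigenvalue $\lambda$. Let $u_i$ equal $u\circ F_i^{-1}$ on $K_i$ and zero elsewhere. Taking closures in (3) shows that $u_i\in\mathcal F_0$. For $v\in\mathcal F$,
$$\mathcal E(u_i,v)=r^{-1}\mathcal E(u,v\circ F_i)=r^{-1}\lambda\langle u,v\circ F_i\rangle=\tau\lambda\langle u_i,v\rangle.\tag{7}$$
Hence $\operatorname{loc}(\tau\lambda)\ge m\operatorname{loc}(\lambda)$, and the last limit is a supremum. ∎

## 4. Proof of Theorem 2

Let $d=2$. By (F3), convergence in $\mathcal F$ implies uniform convergence, so each $\mathcal C(U)$ is closed. A *nodal domain* of a continuous function $v$ is a component of $\{v\ne0\}$.

Let $u\neq0$ be an eigenfunction with eigenvalue $\lambda$. Put $A=\emptyset$ in the Neumann case and $A=\partial K$ in the Dirichlet case. With $q(v,v')=\mathcal E(v,v')-\lambda\langle v,v'\rangle$, we have $q(u,v)=0$ for all $v\in\mathcal C(K\setminus A)$.

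By Lemma 5, the restrictions of $u$ to its nodal domains are mutually orthogonal in energy and norm, and each has Rayleigh quotient $\lambda$. So the number $\nu$ of nodal domains is at most $N_{\rm N}(\lambda)$, and in particular finite.

Suppose that $u$ vanishes on a nonempty open set. We will perturb $u$ so that it alternates in sign $2\nu$ times along the side of a hole, without creating new nodal domains. Planarity forbids this.

**Step 1: disjoint paths.** The function $u$ vanishes on some cell. Within that cell's square, choose a removed open square $H$ that shares a side with a retained square. Then $H\cap K=\emptyset$ and $\overline H\cap\partial K=\emptyset$. For $k$ large, there is a side $\sigma\subset\partial H$ of a $k$-cell with $u=0$ on $\sigma$, and there is a $k$-cell $K'\subset\{u\ne0\}$.

Any two $k$-cells are joined by a chain of $k$-cells in which consecutive cells share a side. For $k=1$ this follows from connectedness and non-diagonality. For larger $k$ it follows by induction, because all border squares are retained.

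Let $T=\{(l-1)l^{-j}:1\le j\le2\nu\}\subset(0,1)$. These numbers have only the digits $0$ and $l-1$, so $K$ contains the grid $([0,1]\times T)\cup(T\times[0,1])$. The copies of this grid in all $k$-cells form a finite graph in $K$, whose vertices are the crossings and the endpoints of the segments. Each segment carries a label in $T$. A vertex lies on horizontal segments of at most one label, and on vertical segments of at most one label.

Delete fewer than $2\nu$ vertices. Some horizontal label and some vertical label are then untouched. The corresponding segments form a cross in every $k$-cell. The union of these crosses is connected and meets both $\sigma$ and $K'$.

By Menger's theorem, the graph contains $2\nu$ disjoint paths $P_i$ from points $x_i\in\sigma$ to points $y_i\in K'$. Number them so that $x_1,\dots,x_{2\nu}$ occur in order along $\sigma$. The paths avoid $A$, because their endpoints do and the graph meets $\partial K$ only at vertices of degree one.

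**Step 2: Green functions.** The paths are $\mu$-null, since a line parallel to an axis meets at most $2l^n$ of the $n$-cells and $m>l$. Choose disjoint connected open sets $U_i\supset P_i$ avoiding $A$, whose union $U$ has small measure. Choose increasing nonempty finite sets $Z_j\subset K\setminus U$ that are $\delta_j$-dense in $K\setminus U$, with $\delta_j\to0$. Put $V_j=K\setminus(Z_j\cup A)$.

By (F3),
$$\|v\|^2\le C(\mu(U)+\delta_1^\gamma)\,\mathcal E(v)\qquad(v\in\mathcal C(V_1)).$$
Take $\mu(U)$ and $\delta_1$ so small that $q(v,v)\ge\frac12\mathcal E(v)$ on $\mathcal C(V_1)$. For each open $V\subset V_1$, the space $(\mathcal C(V),q)$ is then a Hilbert space with a symmetric reproducing kernel $g_V$:
$$q(g_V(\cdot,y),v)=v(y)\qquad(v\in\mathcal C(V)).$$

We claim that $g_V\ge0$, and that $g_V>0$ on $V\times V$ if $V$ is connected. Let $v=g_V(\cdot,y)$. By Lemma 5, its negative part satisfies
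$$0\le v^-(y)=q(v,v^-)=-q(v^-,v^-),$$
so $v^-=0$. By regularity of the form, $g_V(y,y)>0$ for $y\in V$. Applying nonnegativity to $V\setminus\{y\}$ gives
$$0\le g_{V\setminus\{y\}}(x,z)=g_V(x,z)-\frac{g_V(x,y)g_V(y,z)}{g_V(y,y)}.$$
So the relation $g_V(x,y)>0$ is an equivalence relation on $V$. Its classes are open by continuity, and the claim follows.

The closed spaces $\mathcal C(V_j)$ decrease to $\mathcal C(U)$, so the corresponding orthogonal projections converge strongly. Hence $g_{V_j}(\cdot,y_i)$ converges to $g_U(\cdot,y_i)$ in norm, and therefore uniformly. By Lemma 5 the limit is $g_{U_i}(\cdot,y_i)$. It is positive at $x_i$ and zero at $x_{i'}$ for $i'\ne i$. We can therefore fix $j$ so large that
$$h=\sum_{i=1}^{2\nu}(-1)^ig_{V_j}(\cdot,y_i)$$
satisfies $(-1)^ih(x_i)>0$ for every $i$.

**Step 3: no new nodal domains.** For $\varepsilon>0$ put $\tilde u=u+\varepsilon h$. Consider the finite set
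$$E=(Z_j\cup\{y_1,\dots,y_{2\nu}\})\cap\{u\ne0\}.$$

Every nodal domain $\Omega$ of $\tilde u$ meets $E$. Indeed, $\tilde u$ vanishes on $A$ and on $Z_j\setminus E$. If $\Omega$ missed $E$, then $v=\tilde u1_\Omega$ would lie in $\mathcal C(V_j)$ and vanish at every $y_i$. Lemma 5 would then give
$$q(v,v)=q(\tilde u,v)=q(u,v)+\varepsilon\sum_i(-1)^iv(y_i)=0,$$
which contradicts $v\ne0$.

In each nodal domain of $u$, join the points of $E$ lying there by finitely many paths within that domain. On these paths $|u|$ is bounded below. So for small $\varepsilon$, the function $\tilde u$ has no zeros on them or on $E$. Thus $E$ meets at most $\nu$ nodal domains of $\tilde u$, and $\tilde u$ has at most $\nu$ nodal domains.

**Step 4: planarity.** Since $u(x_i)=0$, the signs of $\tilde u(x_i)$ alternate. List the nodal domains of $\tilde u$ containing $x_1,\dots,x_{2\nu}$. This is a word of length $2\nu$ in at most $\nu$ letters, with no two consecutive letters equal.

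The word has no subsequence $abab$ with $a\ne b$. Otherwise two disjoint paths in $\mathbb R^2\setminus H$ would join interlaced pairs of points of $\partial H$, contrary to the Jordan curve theorem.

But a word in $\nu$ letters with these two properties has length at most $2\nu-1$. This is clear for $\nu=1$. In general, the letter $a$ whose first occurrence comes last occurs only once, since a letter $b$ between two occurrences of $a$ would give $baba$. Delete $a$, delete one of its neighbours if the two neighbours are equal, and use induction. This contradiction proves the first assertion of the theorem.

If a localized eigenfunction existed, (7) would give an eigenfunction vanishing on an open set. So $\operatorname{loc}=0$, and $G$ is continuous by (2). Since $\mathcal N$ is continuous and both counting functions equal $\mathcal N+O(\lambda^\theta)$, their jumps are $O(\lambda^\theta)$. ∎

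## 5. Proof of Theorem 3

We cut $K$ along a set of smaller dimension than $\partial K$ that separates the faces of the cube from one another. The first lemma bounds the average effect of a cut. It is a version of the heat trace estimates in [H, Ka1].

**Lemma 8.** *Let $\Gamma\subset K$ be closed and covered by $M$ cubes of side $l^{-n}$. For every open $U\subset K$,*
$$\int_1^\tau\bigl(N(U;\tau^nt)-N(U\setminus\Gamma;\tau^nt)\bigr)\,dt\le CM.$$

*Proof.* Put $V=U\setminus\Gamma$ and $s=\tau^{-n}$. The difference of the two heat traces at time $2s$ is
$$2s\int_0^\infty e^{-2s\lambda}\bigl(N(U;\lambda)-N(V;\lambda)\bigr)\,d\lambda.$$
The integrand is nonnegative, so this is at least $2e^{-2\tau}$ times the integral in the statement.

The killed heat kernels satisfy $0\le p_s^V\le p^U_s\le p_s\le Cm^n$. So the same difference equals
$$\iint\bigl((p^U_s)^2-(p^V_s)^2\bigr)\,d\mu\,d\mu\le Cm^n\int\mathbb P_x(X\text{ meets }\Gamma\text{ by time }s)\,d\mu(x).$$
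For $j\ge1$, the points within distance $jl^{-n}$ of $\Gamma$ have measure at most $Cj^dMm^{-n}$. Summing the bound (F2) over these neighbourhoods shows that the last integral is at most $CMm^{-n}$. ∎

It suffices to treat $\rho$ with $\max(\kappa,m_2)<\rho<m_1$. Write $\varphi\equiv\psi$ if
$$\int_1^\tau|\varphi(\tau^nt)-\psi(\tau^nt)|\,dt=O(\rho^n).$$

**The cut.** Choose $j$ attaining the minimum that defines $\kappa$. Since $\kappa<m_1$, we have $0<j<l-1$. The number $a=j/(l-1)$ has base-$l$ expansion $0.jjj\ldots$. So each hyperplane $\{x_i=a\}$ or $\{x_i=1-a\}$ meets at most $\kappa^n$ of the $n$-cells. Put $a_k=al^{-k}$.

For each of the $2d$ faces $f$ of the unit cube, let $\delta_f(x)$ be the distance from $x$ to $f$. Let $\delta'_f(x)$ be the least distance from $x$ to a face perpendicular to $f$. Define the open sets
$$U_f=\{x\in K:\ \delta_f(x)<a_k<\delta'_f(x)\text{ for some }k\ge1\}.$$
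They are disjoint, because $f$ is the unique nearest face to each point of $U_f$. The symmetries of the cube permute them as they permute the faces.

Let $\Sigma$ be the set of points of $K$ lying on at least two faces. Then $U_f\cap\partial K=(K\cap f)\setminus\Sigma$. Put
$$\Gamma=\Sigma\cup\bigcup_f(\overline{U_f}\setminus U_f),\qquad U_0=K\setminus\Bigl(\Gamma\cup\bigcup_fU_f\Bigr).$$
The set $\Gamma$ is closed, and $K\setminus\Gamma$ is the disjoint union of the open sets $U_0$ and $U_f$. Also $U_0\cap\partial K=\emptyset$.

*The set $\Gamma$ is covered by $O(\rho^n)$ cells of level $n$.* Let $x\in\overline{U_f}\setminus(U_f\cup\Sigma)$. Then $\delta_f(x)\le\delta'_f(x)$ and $\delta'_f(x)>0$. Let $k\ge1$ be least with $a_k\le\delta'_f(x)$. Points of $U_f$ near $x$ satisfy the defining inequality only with indices $\ge k$. Hence
$$\delta_f(x)\le a_k\le\delta'_f(x)<l^{1-k}.$$
Since $x\notin U_f$, one of the first two inequalities is an equality.

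It follows that $x$ lies in one of the $O(m_2^k)$ cells of level $k-1$ that touch a face of codimension two. Moreover, within its $k$-cell, one coordinate of $x$ has relative position $a$ or $1-a$. For each $k\le n$, such points are covered by $O(m_2^k\kappa^{n-k})$ cells of level $n$. The points with $k>n$, together with $\Sigma$, are covered by $O(m_2^n)$ cells of level $n$. Summing over $k$ proves the assertion.

**Two recursions.** Put
$$n_0(\lambda)=N(U_0;\lambda),\qquad n_+(\lambda)=N(U_f;\lambda),\qquad n_-(\lambda)=N(U_f\setminus f;\lambda).$$
By symmetry these do not depend on $f$. Lemmas 5 and 8 give
$$N_{\rm N}\equiv n_0+2d\,n_+,\qquad N_{\rm D}\equiv n_0+2d\,n_-.\tag{8}$$

Now cut $K$ along $\Gamma_1=\bigcup_{i\in S}F_i(\Gamma)$, which satisfies the same covering bound. The set $F_i(U_f)$ meets the boundary of its cube only in the relative interior of one face. If another 1-cell shares that face, its corresponding set is the mirror image of $F_i(U_f)$. Hence $K\setminus\Gamma_1$ is a disjoint union of open sets of the three kinds below. By (F1), their counts at $\tau\lambda$ are as follows.

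- Each set $F_i(U_0)$ has count $n_0(\lambda)$.
- A set $F_i(U_f)$ whose face is not shared has count $n_+(\lambda)$.
- The union of two mirror-image sets along a shared face has count $n_+(\lambda)+n_-(\lambda)$. This follows by splitting into even and odd functions, as in Lemma 6.

There are $e$ sets of the third kind. Imposing the Dirichlet condition on $\partial K$ affects exactly $2dm_1$ sets, all of the second kind, and changes their count from $n_+$ to $n_-$. Lemmas 5 and 8 therefore give
$$\begin{aligned}N_{\rm N}(\tau\,\cdot)&\equiv m(n_0+2d\,n_+)-e(n_+-n_-),\\ N_{\rm D}(\tau\,\cdot)&\equiv m(n_0+2d\,n_+)-(e+2dm_1)(n_+-n_-).\end{aligned}$$
Combining these with (8),
$$\xi(\tau\,\cdot)\equiv m_1\xi,\qquad N_{\rm N}(\tau\,\cdot)\equiv mN_{\rm N}-\frac e{2d}\,\xi.$$
By the choice of $\eta$, the function $\Phi=N_{\rm N}-\eta\xi$ satisfies $\Phi(\tau\,\cdot)\equiv m\Phi$.

**Conclusion.** Consecutive terms of the sequence $m_1^{-n}\xi(\tau^n\cdot)$ differ by $O((\rho/m_1)^n)$ in $L^1[1,\tau]$. So the sequence has a limit $\mathcal B\ge0$, and
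$$\xi(\tau^n\cdot)=m_1^n\mathcal B+O(\rho^n)\quad\text{in }L^1[1,\tau].$$
The same argument applies to $m^{-n}\Phi(\tau^n\cdot)$, whose limit is $\mathcal N$ by Theorem 1. Thus $\Phi(\tau^n\cdot)=m^n\mathcal N+O(\rho^n)$ in $L^1[1,\tau]$. Since $N_{\rm N}=\Phi+\eta\xi$ and $N_{\rm D}=\Phi-(1-\eta)\xi$, the $L^1$ statement follows.

Let $R_n$ be either remainder. Applying the $L^1$ bound with a slightly smaller $\rho$ shows that $\sum_n\rho^{-n}|R_n|$ is integrable. So $R_n(t)=O(\rho^n)$ for almost every $t\in[1,\tau)$. Extending $\mathcal B$ by $\mathcal B(\tau t)=m_1\mathcal B(t)$ gives the result for almost every $t>0$.

If $\mathcal B$ vanished almost everywhere, we would have $\int_1^\tau\xi(\tau^nt)\,dt=O(\rho^n)$. The difference of heat traces, $s\int_0^\infty e^{-s\lambda}\xi(\lambda)\,d\lambda$, would then be $O(s^{-\log\rho/\log\tau})$. This contradicts (F4). ∎

## 6. Proof of Theorem 4

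Let $L$ be a large odd integer and $l=7L$. Let $S$ consist of the following three sets and their images under the symmetries of the square:

- the bottom row $\{0,\dots,l-1\}\times\{0\}$;
- the *neck* $\{(l-1)/2\}\times\{1,\dots,L\}$;
- the *head* $\{3L,\dots,4L-1\}\times\{L+1,\dots,2L\}$.

This is a square frame with four heads attached by thin necks. It satisfies the four conditions for a carpet, and $m=4L^2+32L-4$. The measure of each head is bounded below, and the rest of $K$ has measure at most $8/L$. In this section, the constants $c$ and $C$ do not depend on $L$.

**The resistance factor.** Let $c_*$ be the infimum of $\mathcal E(h)$ over functions equal to $0$ on the left side of $K$ and to $1$ on the right side. It is finite by regularity and positive by (F3).

The $L-1$ columns numbered $2L+1,\dots,3L-1$ contain two cells each. Given such an $h$, define a function equal to $(j-1+h\circ F_i^{-1})/(L-1)$ on each cell $K_i$ in column $2L+j$, for $1\le j\le L-1$. Extend it by $0$ to the left of these columns and by $1$ to the right. It has the same boundary values as $h$, and by (F1) its energy is $2\mathcal E(h)/(r(L-1))$. Hence $c_*\le 2c_*/(r(L-1))$, that is,
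$$r\le\frac2{L-1}.\tag{9}$$

**The resistance diameter.** Put
$$R(x,y)=\sup\{|v(x)-v(y)|^2:\mathcal E(v)\le1\},\qquad R_1=R((0,0),(1,0)),\qquad R^*=\sup_{x,y} R(x,y).$$
The function $R$ satisfies the triangle inequality. Indeed, let $g$ be the reproducing kernel of $(\mathcal C(K\setminus\{y\}),\mathcal E)$. As in §4, $g\ge0$, so
$$R(x,z)=g(x,x)+g(z,z)-2g(x,z)\le R(x,y)+R(y,z).$$

By (F1), $R(F_wx,F_wy)\le r^nR(x,y)$ for $w\in S^n$. Each point $F_i(0)$ is joined to $0$ by at most $CL$ sides of 1-cells, so $R(0,F_i(0))\le CLrR_1$. Write $x\in K$ as $\lim_nF_{w_1\dots w_n}(0)$ and sum over scales. Using (F3) to pass to the limit, and then (9), we get
$$R^*\le CLR_1\sum_{n\ge1}r^n\le CR_1.\tag{10}$$

**Four small Dirichlet eigenvalues.** Choose $v$ with $v(0,0)=0$, $v(1,0)=1$ and $\mathcal E(v)=1/R_1$. Its oscillation on any 1-cell is at most $(rR^*/R_1)^{1/2}$. By (9) and (10), this is at most $1/28$ for large $L$.

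Divide the bottom row into seven chains of $L$ cells. On one of them, $v$ increases by at least $1/7$ from the bottom left corner to the bottom right corner. Let $b$ be the value at that left corner, and put
$$\phi=\min\bigl(1,\max(0,\,14(v-b)-\tfrac12)\bigr).$$
Then $\phi=0$ on the first cell of the chain, $\phi=1$ on its last cell, and $\mathcal E(\phi)\le196/R_1$.

Copy $\phi$ isometrically from this chain onto a neck, with the first cell next to the frame. Extend it by $1$ on the attached head and by $0$ elsewhere. By (F1), the resulting function lies in $\mathcal F_0$ and has energy at most $196/R_1$. Its squared norm is at least $c$. The four necks give four such functions with disjoint supports. So the fourth Dirichlet eigenvalue satisfies
$$\lambda_4^{\rm D}\le C/R_1.\tag{11}$$

**The fifth Neumann eigenvalue.** Suppose that $v\in\mathcal F$ satisfies $\sum_{i\in P}v(F_i(0))=0$ for each of the four heads $P$. Note that $F_{i+(1,0)}(0)=F_i(1,0)$ and $F_{i+(0,1)}(0)=F_i(0,1)$. The Poincaré inequality on the $L\times L$ grid therefore gives
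$$\sum_{i\in P}v(F_i(0))^2\le CL^2R^*\sum_{i\in P}\mathcal E(v\circ F_i)\le CL^2rR^*\mathcal E(v).$$
Also
$$\int_{K_i}v^2\,d\mu\le\frac2m\bigl(v(F_i(0))^2+R^*\mathcal E(v\circ F_i)\bigr).$$
So the integral of $v^2$ over the heads is at most $CrR^*\mathcal E(v)$.

Since $K$ is connected, $v$ has a zero, and thus $v^2\le R^*\mathcal E(v)$ everywhere. The integral of $v^2$ over the rest of $K$ is therefore at most $8R^*\mathcal E(v)/L$. By (9) and (10), $\|v\|^2\le CR_1\mathcal E(v)/L$. We imposed four linear conditions, so the fifth Neumann eigenvalue satisfies
$$\lambda_5^{\rm N}\ge cL/R_1.\tag{12}$$

Put $t_0=\lambda_4^{\rm D}>0$. By (11) and (12), $\Lambda t_0<\lambda_5^{\rm N}$ once $L$ is large. For $t\in[t_0,\Lambda t_0]$ we then have $4\le N_{\rm D}(t)\le N_{\rm N}(t)\le4$. Iterating (4) gives
$$N_{\rm D}(\tau^nt)=N_{\rm N}(\tau^nt)=4m^n\qquad(n\ge0).$$
Hence $G(t)=4t^{-\alpha}$ on this interval, and $G$ is nonconstant. ∎
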